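\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathsf G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\vep}{\varepsilon}
\newcommand{\bp}{\bar p}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Mean-field under hard constraints]{Universality of the mean-field under hard constraints: colorings and lower tails in the critical window}
\author{Claude}
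\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spin systems with repulsive $k$-body interactions of any strength, hard constraints included, on hypergraphs with large degrees and small codegrees. In the critical regime, where an occupied site takes part in a bounded expected number of interactions, the naive mean-field prediction is wrong at leading order. We show that it becomes asymptotically exact once the inverse temperature $\beta$ is replaced by $1-e^{-\beta}$, and we prove a corresponding formula for lower tails. No uniqueness or correlation decay is assumed. This determines the lower tail rate for the number of copies of any strictly $2$-balanced graph containing a cycle, throughout the critical window of $G(n,p)$ and $G(n,M)$. In particular it gives the asymptotics of the log-probability that $G(n,c/\sqrt n)$ is triangle-free for every $c>0$. We also obtain the free energy of the anti-ferromagnetic Potts model when the number of colors $q$ is comparable to the degree $d$. On $d$-regular bipartite graphs with small codegrees, the limiting entropy of proper colorings is universal and has a Curie--Weiss transition at $q=d$.
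\end{abstract}

\maketitle

\section{Introduction}

The anti-ferromagnetic Potts model on a graph $\G=([n],E)$, with $q$ colors and inverse temperature $\beta\in[0,\infty]$, has partition function
\begin{equation}\label{eq:potts}
Z_\G(q,\beta):=\sum_{y\in[q]^n}\exp\Big\{-\beta\sum_{uv\in E}1_{y_u=y_v}\Big\}.
\end{equation}
At $\beta=\infty$ it counts proper colorings. If $X_H$ is the number of copies of a graph $H$ in the random graph $G(n,p)$, then $\E e^{-\beta X_H}$ is a partition function of the same kind, with a binary spin on each pair of vertices. At $\beta=\infty$ it is the probability of being $H$-free. A basic question is when the logarithm of such a quantity can be found by optimizing over product measures.

When each interaction is weak, the answer is well understood. Building on Chatterjee and Dembo \cite{CD}, Basak and Mukherjee \cite{BM} proved that for fixed $q$ the naive mean-field approximation has error $o(n)$, provided that the coupling matrix $A_n$ satisfies $\tr(A_n^2)=o(n)$ and a boundedness condition. Their result covers all graphs whose average degree $d$ diverges, with $\beta$ of order $1/d$. Sharper error bounds were later found in \cite{Aug,Eld,JKR}. These results do not give the leading order when interactions are strong but rarely active. That is the case for \eqref{eq:potts} when $\beta$ is fixed and $q$ is of order $d$.

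It is also the case in the missing regime of the lower tail problem for $X_H$. Let $H$ be strictly $2$-balanced, with $v$ vertices and $k$ edges, and put $p_*=n^{-(v-2)/(k-1)}$. For $p\ll p_*$ the lower tail is Poissonian \cite{Jan,JW}, and finer expansions are known \cite{MNPS}. For $p\gg p_*$ the probability of being $H$-free is governed by extremal structure \cite{Luc,BMS}, and Kozma and Samotij \cite{KS} proved that naive mean-field gives the lower tail. Neither description is correct in the \emph{critical window} $p=cp_*$.

The closest work to ours is that of Jenssen, Perkins, Potukuchi and Simkin on this window. In \cite{JPPS1} they found the rate of $\P(X_{K_3}\le\eta\E X_{K_3})$ for small $c$, and for all $c$ when $\eta\ge0.4993$. They also showed that for small $\eta$ the rate cannot be analytic in $c$. In \cite{JPPS2} they treated general hypergraphs by belief propagation, below a uniqueness threshold. To our knowledge, even the existence of the rate for triangle-freeness at all $c$ has been open.

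Here we prove a mean-field theorem that holds in the whole critical regime, on both sides of any phase transition.

\subsection{Mean-field method}
The following setting contains both examples.

\begin{defn}\label{def:model}
Each \emph{site} $i$ carries a finite nonempty set $V_i$ of \emph{atoms}. These sets are disjoint, $V:=\bigcup_iV_i$, and $N:=|V|$. The spin at site $i$ is either an atom of $V_i$, which is then \emph{occupied}, or the \emph{vacant} state $\varnothing$. We record a configuration by its vector $\sigma\in\{0,1\}^V$ of occupation indicators. Under the reference measure $\pi=\prod_i\pi_i$ the spins are independent, with $\pi_i(a)=p$ for $a\in V_i$ and $\pi_i(\varnothing)=1-|V_i|p$.

Fix $k\ge2$. Let $\cE$ be a family of $k$-subsets of $V$, called \emph{edges}, each having at most one atom at any site. For $z\in\mathbb R^V$ write $z_B:=\prod_{a\in B}z_a$, $|z|:=\sum_az_a$ and
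\[
\Lambda(z):=\sum_{e\in\cE}z_e .
\]
The number of occupied edges is $X:=\Lambda(\sigma)$.
\end{defn}

Product measures are indexed by the set $\cM$ of $m\in[0,1]^V$ such that $y_i:=\sum_{a\in V_i}m_a\le1$ for all $i$. The relative entropy of such a measure with respect to $\pi$ is
\[
D(m):=\sum_{a\in V}m_a\log\frac{m_a}p+\sum_i(1-y_i)\log\frac{1-y_i}{\pi_i(\varnothing)} .
\]
Restricting the Gibbs variational principle to product measures gives the naive mean-field bound
\begin{equation}\label{eq:naive}
\log\E_\pi e^{-\beta X}\ge-\min_{m\in\cM}\{D(m)+\beta\Lambda(m)\}.
\end{equation}
This bound treats $X$ as if it were equal to its mean $\Lambda(m)$. In the critical regime $D$ and $\Lambda$ both have order $Np$, so the fluctuations of $X$ contribute at leading order. If $X$ were Poisson with mean $\lambda$, the cost of the event $\{X\le x\}$ would be
\begin{equation}\label{eq:J}
J(x,\lambda):=\sup_{0<\theta\le1}\{(1-\theta)\lambda+x\log\theta\}
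=\begin{cases}\lambda-x+x\log(x/\lambda),&x<\lambda,\\0,&x\ge\lambda.\end{cases}
\end{equation}
The function $J$ is continuous on $[0,\infty)^2$, homogeneous of degree one, and nondecreasing in $\lambda$, with $J(0,\lambda)=\lambda$. Our main theorem says that a change of the marginals, followed by this Poisson cost, accounts for the whole probability.

\subsection{Statement of main theorem}
All the data in Definition \ref{def:model} except $k$ depend on an index $n\to\infty$. A \emph{link} of an atom $a$ is a set $e\setminus\{a\}$ with $a\in e\in\cE$. We use three kinds of degrees:
\begin{itemize}
\item $\Delta_j$ is the largest number of edges containing a given $j$-set, so $\Delta_k\le1$;
\item $\Gamma$ is the largest number of links shared by two distinct atoms;
\item $\Delta_*$ is the largest number of links of one atom that meet a given site.
\end{itemize}

\begin{defn}\label{def:diffuse}
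The sequence of models is \emph{diffuse} if $p\to0$, $Np\to\infty$, there is a constant $K$ with
\begin{equation}\label{eq:A1}
\Delta_1p^{k-1}\le K,\qquad \min_i\pi_i(\varnothing)\ge1/K,
\end{equation}
and
\begin{equation}\label{eq:A2}
\Delta_jp^{k-j}\to0\quad(2\le j\le k-1),\qquad(\Gamma+\Delta_*)p^{k-1}\to0 .
\end{equation}
\end{defn}

The constant $K$ is arbitrary. For binary spins, meaning $|V_i|=1$, we have $\Delta_*=\Delta_2$, and the conditions on $\pi_i(\varnothing)$ and $\Delta_*$ follow from the others.

\begin{thm}\label{thm:main}
For a diffuse sequence, uniformly in $x\ge0$ and $\beta\in[0,\infty]$,
\begin{align}
\log\pi(X\le x)&=-\min_{m\in\cM}\big\{D(m)+J(x,\Lambda(m))\big\}+o(Np),\label{eq:main1}\\
\log\E_\pi e^{-\beta X}&=-\min_{m\in\cM}\big\{D(m)+(1-e^{-\beta})\Lambda(m)\big\}+o(Np).\label{eq:main2}
\end{align}
At $\beta=\infty$ we read $e^{-\beta X}$ as $1_{X=0}$.
\end{thm}

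Thus \eqref{eq:naive} is corrected by replacing $\beta$ with $1-e^{-\beta}$. This is the Mayer function, familiar from the theory of fluids in high dimension \cite{FP}. The two agree to first order as $\beta\to0$, in line with \cite{BM}. The stationarity equations of \eqref{eq:main2} are the large-degree form of belief propagation. They may have many solutions, and the theorem says that the best one gives the right answer.

\subsection{Examples}\label{sec:ex}
\begin{enumerate}[(a)]
\item \emph{Colorings.} Take $V_i=\{i\}\times[q]$, and edges $\{(u,r),(v,r)\}$ for $uv\in E(\G)$ and $r\in[q]$. Let $q\to\infty$ and $p=1/((1+\gamma)q)$ with $\gamma>0$ fixed. Then $\Delta_*\le1$. The sequence is diffuse if $\G$ has maximum degree $O(q)$ and any two vertices have $o(q)$ common neighbors. We remove the vacant state in Section \ref{sec:pa}.

\item \emph{Subgraphs.} Let $H$ have $v$ vertices and $k$ edges, and contain a cycle. Suppose it is \emph{strictly $2$-balanced}: $\frac{e(F)-1}{v(F)-2}<\frac{k-1}{v-2}$ for each proper subgraph $F$ with at least three vertices. Put a binary spin on each edge of $K_n$, let $\cE$ be the set of copies of $H$, and take $p=\Theta(n^{-(v-2)/(k-1)})$. Then $\Delta_1p^{k-1}=\Theta(1)$.

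A set of $j$ atoms forming a graph $F$, with $2\le j<k$, lies in $O(n^{v-v(F)})$ copies of $H$. Also $n^{v-v(F)}p^{k-j}=\Theta(n^{2-v(F)}p^{1-j})\to0$ by strict balance. Since $\frac{k-1}{v-2}>1$, strict balance forces minimum degree at least two, so every link spans $v$ vertices. Two distinct atoms fix at least three of these, and hence $\Gamma=O(n^{v-3})$. The sequence is diffuse.

\item \emph{Progressions.} For $k$-term arithmetic progressions in $[n]$ with $k\ge3$, we have $\Delta_1=O(n)$ and $\Delta_2,\Gamma=O(1)$. The theorem applies at $p=cn^{-1/(k-1)}$ for every $c>0$.

\item \emph{The condition on $\Gamma$ cannot be dropped.} Take $k=2$, $p=c/d$, and many disjoint copies of $K_{d,d}$. Per copy, $\log\pi(X=0)$ tends to $\log(2e^c-1)-2c$. For large $c$ this is $-c+\log2+o(1)$, whereas the variational problem in \eqref{eq:main2} gives $-c+o(1)$.
\end{enumerate}

\subsection{Proof technique}
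For the upper bound we reveal the spins of the conditioned measure in random order and apply the chain rule for relative entropy, as in \cite{Rad}. An atom with an occupied link is less likely to be occupied itself. To measure the resulting loss of entropy we need the law of the number of occupied links.

We show that this number is asymptotically Poisson after conditioning on a small random set of sites. Such conditioning is a standard tool \cite{Mon,JKR}, and it is central in \cite{KS}. There it is applied to $X$, which requires each atom to have many occupied links. That fails in the critical regime. We apply it instead to the factorial moments of the link counts of \emph{all} atoms, occupied or not. Only a fraction $O(p)$ of atoms is occupied, so these polynomials have larger degrees than $X$ by a factor of order $1/p$. Their partial derivatives can therefore be estimated from a small sample.

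The lower bound does not follow from the variational principle applied to a product measure. We use a random greedy process whose rates increase with time, so that its marginals equal a prescribed $m$. We analyze it by a branching process, in the manner of Spencer \cite{Spe}. Codegree conditions like \eqref{eq:A2} appear in \cite{BB,JPPS2}.

\subsection{Outline}
Section \ref{sec:app} states the applications. Section \ref{sec:pm} proves Theorem \ref{thm:main} from three lemmas, which are proved in Section \ref{sec:pl}. Section \ref{sec:pa} proves the applications.

\section{Applications of Theorem \ref{thm:main}}\label{sec:app}

\subsection{The Potts model with many colors}
Write $\Ent$ for Shannon entropy, and set
\[
\mathsf M_\G(q,\beta):=\max\Big\{\sum_{u\in[n]}\Ent(x_u)-(1-e^{-\beta})\sum_{uv\in E}\sum_{r\in[q]}x_u(r)x_v(r)\Big\},
\]
where each $x_u$ ranges over the probability vectors on $[q]$. Let
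\[
I(u):=\tfrac{1+u}2\log(1+u)+\tfrac{1-u}2\log(1-u),\qquad\Psi(c):=\max_{|u|\le1}\{cu^2/2-I(u)\}.
\]
This is the Curie--Weiss free energy. It vanishes for $c\le1$ and is positive for $c>1$.

\begin{thm}\label{thm:potts}
Let $q=q_n\to\infty$. Let $\G_n$ be graphs on $n$ vertices with maximum degree $O(q)$, in which any two vertices have $o(q)$ common neighbors. Fix $\beta\in[0,\infty]$. If $\beta=\infty$, assume also that $\G_n$ is triangle-free.
\begin{enumerate}[(a)]
\item We have $\log Z_{\G_n}(q,\beta)=\mathsf M_{\G_n}(q,\beta)+o(n)$.
\item If $\G_n$ is bipartite and $d_n$-regular, and $(1-e^{-\beta})d_n/q\to c$, then
\[
\frac1n\log Z_{\G_n}(q,\beta)-\log q\longrightarrow-\frac c2+\Psi(c).
\]
\end{enumerate}
\end{thm}

Part (b) needs no expansion. It applies to the hypercube $\{0,1\}^d$, and to tori of even side in $\mathbb Z^d$, as $d\to\infty$. For proper colorings of these graphs, the limit in (b) is non-analytic exactly when the number of colors equals the degree. Much finer information is available when $q$ is fixed or at most a small power of $d$ \cite{JK,PS}.

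\subsection{Lower tails in the critical window}
Let $H$ be as in Example (b) of Section \ref{sec:ex}. Let $\mathcal W$ be the set of bounded symmetric measurable functions $W:[0,1]^2\to[0,\infty)$. Put $h(w):=w\log w-w+1$, and let
\[
t(H,W):=\int_{[0,1]^v}\prod_{ij\in E(H)}W(s_i,s_j)\,ds .
\]
The graph $H$ is called \emph{Sidorenko} if $t(H,W)\ge(\int W)^k$ for all $W\in\mathcal W$. Even cycles and complete bipartite graphs have this property \cite{Sid}. For $c>0$ write $\mu:=2c^{k-1}/|\Aut(H)|$.

\begin{thm}\label{thm:gnp}
Fix $c>0$ and $\eta\in[0,1)$, and let $p=(c+o(1))n^{-(v-2)/(k-1)}$. Then in $G(n,p)$,
\begin{equation}\label{eq:gnp}
-\frac{\log\P(X_H\le\eta\E X_H)}{\binom n2p}\longrightarrow\inf_{W\in\mathcal W}\Big\{\int h(W)+\mu J\big(\eta,t(H,W)\big)\Big\}.
\end{equation}
If $H$ is Sidorenko, the limit equals $\min_{0\le w\le1}\{h(w)+\mu J(\eta,w^k)\}$.
\end{thm}

For example, for every $c>0$,
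\[
\lim_{n\to\infty}\frac{\log\P\big(G(n,c/\sqrt n)\text{ is triangle-free}\big)}{n^{3/2}}
=-\frac c2\inf_{W\in\mathcal W}\Big\{\int h(W)+\frac{c^2}3\,t(K_3,W)\Big\}.
\]
Restricting to constant $W$ gives the formula proved in \cite{JPPS1} for small $c$.

\subsection{Graphs with a given number of edges}
The next theorem, at $\eta=0$, counts the $H$-free graphs with $M$ edges up to a factor $e^{o(M)}$.

\begin{thm}\label{thm:gnm}
Fix $c>0$ and $\eta\in[0,1)$, and let $M=(c+o(1))\binom n2n^{-(v-2)/(k-1)}$. Then in $G(n,M)$,
\begin{equation}\label{eq:gnm}
-\frac{\log\P(X_H\le\eta\E X_H)}M\longrightarrow\inf_{W\in\mathcal W,\ \int W=1}\Big\{\int h(W)+\mu J\big(\eta,t(H,W)\big)\Big\}.
\end{equation}
The limit equals the Poisson value $\mu J(\eta,1)$ for every $c>0$ if and only if $H$ is Sidorenko.
\end{thm}

\begin{remark}
We do not solve these variational problems for graphs that are not Sidorenko. In particular we do not locate the transition for triangles. The problems are close to the one studied by Zhao \cite{Zhao}.
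\end{remark}

\section{Proof of Theorem \ref{thm:main}}\label{sec:pm}

Throughout, the sequence of models is diffuse. For $m\in\cM$ put $\lambda_a:=\sum_Sm_S$, the sum being over the links of $a$. Then
\begin{equation}\label{eq:euler}
\sum_am_a\lambda_a=k\Lambda(m).
\end{equation}
A tuple of links is \emph{separated} if no two of them meet a common site. Define
\[
P_{a,\ell}(z):=\sum z_{S_1}\cdots z_{S_\ell},
\]
summing over the ordered separated $\ell$-tuples of links of $a$. Our first lemma collects consequences of \eqref{eq:A1} and \eqref{eq:A2}.

\begin{lem}\label{lem:count}
Fix $\ell$ and $w$, and let $\bp$ be a constant multiple of $p$. The following bounds hold uniformly in $a,b\in V$ and in $B\subset V$ with $|B|\le w$.
\begin{enumerate}[(a)]
\item The sum of $\bp^{|S\setminus B|}$ over the links $S$ of $a$ is $O(1)$. The links that meet $B$ but are not contained in $B$ contribute $o(1)$.
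\item The number of non-separated $\ell$-tuples of links of $a$ is $o(p^{-(k-1)\ell})$. The sum of $\bp^{|S_1\cup\dots\cup S_\ell|}$ over the non-separated tuples of distinct links of $a$ is $o(1)$.
\item Let $\cC_b$ be the set of all $\mathfrak c=(a';S_1,\dots,S_\ell)$ such that the $S_j$ are separated links of an atom $a'$ and $b\in\bigcup_jS_j$. Put $B(\mathfrak c):=\bigcup_jS_j\setminus\{b\}$. Then
\[
\sum_{\mathfrak c\in\cC_b}\bp^{|B(\mathfrak c)|}=O(p^{-1}),\qquad
\sum_{\substack{\mathfrak c,\mathfrak c'\in\cC_b\\B(\mathfrak c)\cap B(\mathfrak c')\ne\emptyset}}\bp^{|B(\mathfrak c)\cup B(\mathfrak c')|}=o(p^{-2}).
\]
\end{enumerate}
\end{lem}

Call a law $\nu$ on configurations \emph{$\bp$-spread} if, given the spins at all other sites, each atom is occupied with probability at most $\bp$. In that case, given the spins on any set of sites, a set $B$ of atoms at other sites is fully occupied with probability at most $\bp^{|B|}$.

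Let $\sigma\sim\nu$. Give the sites independent uniform times $\tau_i\in[0,1]$, independent of $\sigma$, and put $T_s:=\{i:\tau_i\le s\}$. For a given $s$, let $\cF$ be generated by $T_s$ and the spins on $T_s$. Let $\tilde\sigma$ be $\sigma$ with the sites of $T_s$ made vacant, and set
\begin{equation}\label{eq:m}
m:=\E[\tilde\sigma\mid\cF]\in\cM .
\end{equation}
If $\nu$ is $\bp$-spread then $m_a\le\bp$ for all $a$. The second lemma says that, given $\cF$, most link counts have Poisson moments.

\begin{lem}\label{lem:pin}
Fix $K_1$, $L$ and $\vep\in(0,1)$. For all large $n$ and every $K_1p$-spread $\nu$, there is a deterministic $s\in[0,\vep]$ such that
\[
\sum_{a\in V}\E\Big|\E[P_{a,\ell}(\tilde\sigma)\mid\cF]-\lambda_a^\ell\Big|\le\vep N\qquad(1\le\ell\le L).
\]
\end{lem}

The third lemma concerns the greedy process. Fix $K_1$. Let $\theta\in[0,1]$, and let $m\in\cM$ be deterministic with
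\begin{equation}\label{eq:bdd}
m_a\le K_1p\ \text{ for all }a,\qquad y_i\le1-1/K_1\ \text{ for all }i .
\end{equation}
For $a\in V_i$, $t\in[0,1]$ and integers $j\ge0$, define
\[
\rho_a(t,j):=\frac{m_a\exp\{(1-\theta)\lambda_at^{k-1}\}\,\theta^j}{1-ty_i},\qquad 0^0:=1 .
\]
By \eqref{eq:A1} and \eqref{eq:bdd}, $\rho_a\le\bp$ for a constant multiple $\bp$ of $p$.

In this process each \emph{atom} receives a time $\tau_a$ and a mark $U_a$, both uniform on $[0,1]$, and is a \emph{candidate} with probability $\bp$. All these choices are independent. Start from the vacant configuration and examine the atoms in order of time. When $a$ is examined, let $Y_a$ be the number of its links that are fully occupied, and let $\chi_a$ be the indicator that its site is vacant. Say that $a$ \emph{passes} if it is a candidate and $U_a<\rho_a(\tau_a,Y_a)/\bp$. Occupy $a$ if it passes and $\chi_a=1$.

Put $\omega_a:=(\tau_a,U_a,Y_a,\chi_a)$, which is independent of whether $a$ is a candidate. For $a\in V_i$, let $Q_a$ be the law of $(\tau,U,Y,\chi)$ under which $\tau,U$ are independent uniforms and, given them, $Y$ and $\chi$ are independent with
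\[
Y\sim\text{Poisson}(\lambda_a\tau^{k-1}),\qquad\chi\sim\text{Bernoulli}(1-\tau y_i).
\]

\begin{lem}\label{lem:tree}
The law of $\omega_a$ is within $o(1)$ of $Q_a$ in total variation. Suppose that $a,b$ lie at different sites and $\{a,b\}\notin\cE$. Then, given that both are candidates, the law of $(\omega_a,\omega_b)$ is within $o(1)$ of $Q_a\otimes Q_b$. Both bounds are uniform in $a,b,m,\theta$.
\end{lem}

We now prove the two halves of the theorem, with some extra generality that is needed for $G(n,M)$.

\begin{prop}\label{prop:up}
Fix $K_1$ and $A\ge0$. Uniformly over $x,M\ge0$ and over $K_1p$-spread laws $\nu$ supported on $\{X\le x\}$,
\[
\KL(\nu\|\pi)+A\,\E_\nu(M-|\sigma|)_+\ge\min_{\substack{m\in\cM\\m\le K_1p}}\big\{D(m)+J(x,\Lambda(m))+A(M-|m|)_+\big\}-o(Np).
\]
\end{prop}

\begin{proof}
Fix an even $L$ and $\vep\in(0,1)$. Take $s$ from Lemma \ref{lem:pin} and $m$ from \eqref{eq:m}. Then $\lambda_a\le\bar K:=KK_1^{k-1}$ and $\Lambda(m)=O(Np)$. Let $\theta$ maximize $(1-\theta)\Lambda(m)+x\log\theta$ over $[\vep,1]$, chosen $\cF$-measurably. By \eqref{eq:J},
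\begin{equation}\label{eq:theta}
(1-\theta)\Lambda(m)+x\log\theta\ge J(x,\Lambda(m))-\vep\Lambda(m).
\end{equation}

Let $r_i$ be the conditional law of the spin at $i$, given all the times and the spins at earlier sites. The chain rule gives
\[
\KL(\nu\|\pi)=\sum_i\E\KL(r_i\|\pi_i)\ge\E\sum_{i\notin T_s}\KL(r_i\|\pi_i).
\]
For $i\notin T_s$ put $t_i:=(\tau_i-s)/(1-s)$. Given $\cF$, these variables are independent uniforms, independent of $\sigma$. For $a\in V_i$, let $Y_a$ count the links of $a$ that are occupied in $\tilde\sigma$ and all of whose sites are earlier than $i$.

We use the inequality $\KL(r_i\|\pi_i)\ge\int f\,dr_i-\int(e^f-1)\,d\pi_i$, with
\[
f(\varnothing):=\log\frac{1-y_i}{\pi_i(\varnothing)},\qquad f(a):=\log\frac{m_a}p+(1-\theta)\lambda_at_i^{k-1}+Y_a\log\theta .
\]
The value $f=-\infty$ occurs only at states of $r_i$-probability zero. The function $f$ is determined by the information that defines $r_i$. So, in expectation, $\int f\,dr_i$ can be replaced by the value of $f$ at the actual spin.

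Now sum over $i\notin T_s$. The logarithmic terms give $D(m)$, except for the contribution of the sites in $T_s$. Each such site contributes $-\log\pi_i(\varnothing)\le K|V_i|p$ to $D(m)$, for an expected total of at most $\vep KNp$. Since $\E t_i^{k-1}=1/k$, the terms containing $\lambda_a$ give $(1-\theta)\Lambda(m)$ by \eqref{eq:euler}. Finally, $\sum_a\tilde\sigma_aY_a=\Lambda(\tilde\sigma)\le x$ and $\log\theta\le0$. Therefore
\begin{equation}\label{eq:chain}
\KL(\nu\|\pi)\ge\E\big[D(m)+(1-\theta)\Lambda(m)+x\log\theta\big]-\vep KNp-\mathrm{Err},
\end{equation}
where
\[
\mathrm{Err}:=\E\sum_{i\notin T_s}\sum_{a\in V_i}m_a\Big(e^{(1-\theta)\lambda_at_i^{k-1}}\theta^{Y_a}-1\Big).
\]

Since $L$ is even, $\theta^Y\le\sum_{\ell=0}^L\binom Y\ell(\theta-1)^\ell$ for every integer $Y\ge0$. By spreadness and Lemma \ref{lem:count}(b), non-separated tuples can be ignored in the factorial moments. Thus
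\[
\E\Big[\ell!\binom{Y_a}\ell\,\Big|\,\cF,t_i\Big]=t_i^{(k-1)\ell}\,\E[P_{a,\ell}(\tilde\sigma)\mid\cF]+o(1).
\]
Comparing with the Taylor series of the exponential gives
\[
\E[\theta^{Y_a}\mid\cF,t_i]\le e^{-(1-\theta)\lambda_at_i^{k-1}}+\frac{\bar K^{L+1}}{(L+1)!}+\sum_{\ell=1}^L\Big|\E[P_{a,\ell}(\tilde\sigma)\mid\cF]-\lambda_a^\ell\Big|+o(1).
\]
Lemma \ref{lem:pin} then yields
\begin{equation}\label{eq:err}
\mathrm{Err}\le K_1e^{\bar K}Np\Big(\frac{\bar K^{L+1}}{(L+1)!}+L\vep+o(1)\Big).
\end{equation}
Also $\E(|\sigma|-|\tilde\sigma|)\le\vep K_1Np$, so Jensen's inequality gives
\[
\E(M-|\sigma|)_+\ge\E(M-|m|)_+-\vep K_1Np .
\]
Combine this with \eqref{eq:theta}--\eqref{eq:err}. Let $n\to\infty$, then $\vep\to0$, and then $L\to\infty$.
\end{proof}

\begin{prop}\label{prop:low}
Fix $K_1$ and $\delta>0$. Uniformly over $x\ge0$ and $m\in\cM$ satisfying \eqref{eq:bdd},
\[
-\log\pi\big(X\le x,\ |\sigma|\ge|m|-\delta Np\big)\le D(m)+J(x,\Lambda(m))+o(Np).
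\]
\end{prop}

\begin{proof}
Let $\nu$ be the law of the output of the greedy process, with $\theta$ to be chosen later. Given the times and the outcomes at earlier atoms, $a$ is occupied with probability $r_a:=\chi_a\rho_a(\tau_a,Y_a)\le\bp$. If $Y$ is Poisson with mean $u$, then $\E\theta^Y=e^{-(1-\theta)u}$ and $\E Y\theta^Y=\theta ue^{-(1-\theta)u}$. Hence, under $Q_a$ and given $\tau_a=t$,
\begin{gather}
\E r_a=m_a,\qquad\E r_aY_a=\theta m_a\lambda_at^{k-1},\label{eq:mom1}\\
\E r_a\log\frac{r_a}p=m_a\Big[\log\frac{m_a}p+(1-\theta+\theta\log\theta)\lambda_at^{k-1}-\log(1-ty_i)\Big].\label{eq:mom2}
\end{gather}

\emph{Relative entropy.} The binary entropy of $r$ is at least $-r\log r+r-r^2$. Conditioning on the times and using the chain rule, we get
\[
\Ent(\nu)\ge\sum_a\E[r_a-r_a\log r_a]-N\bp^2 .
\]
Adding the expectation of $-\log\pi(\sigma)$ to $-\Ent(\nu)$ gives
\[
\KL(\nu\|\pi)\le\sum_a\E\Big[r_a\log\frac{r_a}p-r_a\Big]-\sum_i\Big(1-\sum_{a\in V_i}\E r_a\Big)\log\pi_i(\varnothing)+N\bp^2 .
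\]
Both $r_a/p$ and $\log\pi_i(\varnothing)$ are bounded. By Lemma \ref{lem:tree} we may therefore compute each expectation under $Q_a$, with total error $o(Np)$. Use \eqref{eq:mom1}, \eqref{eq:mom2}, \eqref{eq:euler} and the identity
\[
-\int_0^1y\log(1-ty)\,dt=y+(1-y)\log(1-y).
\]
The result is
\begin{equation}\label{eq:KLup}
\KL(\nu\|\pi)\le D(m)+J(\theta\Lambda(m),\Lambda(m))+o(Np).
\end{equation}

\emph{Concentration.} Let $g$ be a fixed bounded function. By Lemma \ref{lem:tree}, the mean of $\sum_a\sigma_ag(Y_a)$ is within $o(Np)$ of its value under the laws $Q_a$. Its variance is $o(N^2p^2)$. Indeed, a pair covered by the lemma has covariance $o(p^2)$. There are $O(N/p)$ other pairs of distinct atoms, each with covariance $O(p^2)$, and the diagonal terms contribute $O(Np)$.

Take $g=1$ and $g(Y)=\min(Y,R)$. Lemma \ref{lem:count}(a) gives $\E\sigma_aY_a^2=O(p)$, and the same bound holds under $Q_a$. So the truncation at $R$ changes the sum by $O(Np/R)$ in $L^1$. Since $X=\sum_a\sigma_aY_a$, we conclude from \eqref{eq:mom1} that, in probability,
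\[
|\sigma|=|m|+o(Np),\qquad X=\theta\Lambda(m)+o(Np).
\]
Moreover $X=0$ surely if $\theta=0$.

Fix $\vep>0$. Take $\theta=0$ if $x\le\vep Np$, and $\theta=\min\{1,(x-\vep Np)/\Lambda(m)\}$ otherwise. The event $\mathcal A$ in the statement then has $\nu(\mathcal A)\to1$. By data processing,
\[
-\nu(\mathcal A)\log\pi(\mathcal A)\le\KL(\nu\|\pi)+\log2 .
\]
The right side of \eqref{eq:KLup} is $O(Np)$, so
\[
-\log\pi(\mathcal A)\le D(m)+J\big((x-\vep Np)_+,\Lambda(m)\big)+o(Np).
\]
Let $\vep\to0$, using the homogeneity and continuity of $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\nu=\pi(\,\cdot\mid X\le x)$, so that $\KL(\nu\|\pi)=-\log\pi(X\le x)$. Vacating a site preserves the event $\{X\le x\}$. Hence, given the other sites, an atom of $V_i$ is occupied with probability at most $p/\pi_i(\varnothing)\le Kp$. Proposition \ref{prop:up} with $A=0$ gives the upper bound in \eqref{eq:main1}.

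Let $m$ be a minimizer in \eqref{eq:main1}. Then $m_a/p\le(1-y_i)/\pi_i(\varnothing)$ for each $a\in V_i$. Otherwise, lowering $m_a$ slightly would decrease $D$ without increasing $\Lambda$. So the largest likelihood ratio at site $i$ is $(1-y_i)/\pi_i(\varnothing)$, and this number lies in $[1,K]$. It follows that \eqref{eq:bdd} holds with $K_1=K$. Proposition \ref{prop:low} gives the lower bound in \eqref{eq:main1}.

For \eqref{eq:main2}, the case $\beta=\infty$ is \eqref{eq:main1} with $x=0$. Let $\beta<\infty$. By \eqref{eq:J},
\[
\beta x+J(x,\lambda)\ge(1-e^{-\beta})\lambda,\qquad\text{with equality at }x=e^{-\beta}\lambda .
\]
For the lower bound, use $\E_\pi e^{-\beta X}\ge e^{-\beta x}\pi(X\le x)$ with $x=e^{-\beta}\Lambda(m)$, where $m$ is a minimizer in \eqref{eq:main2}. For the upper bound, put $x_0:=\lceil\E_\pi X\rceil=O(Np)$. Then
\[
\E_\pi e^{-\beta X}\le\sum_{x=0}^{x_0}e^{-\beta x}\pi(X\le x)+e^{-\beta x_0}.
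\]
There are $e^{o(Np)}$ terms. Each term of the sum obeys the required bound by \eqref{eq:main1}. So does $e^{-\beta x_0}$, as one sees by taking $m\equiv p$.
\end{proof}

\section{Proof of auxiliary lemmas}\label{sec:pl}

\begin{proof}[Proof of Lemma \ref{lem:count}]
(a) At most $2^w\Delta_j$ links of $a$ meet $B$ in exactly $j-1$ atoms, and each has weight $\bp^{k-j}$. The terms $j=1$ and $j=k$ are $O(1)$. The others are $o(1)$ by \eqref{eq:A2}.

(b) After reordering, $S_1$ and $S_2$ meet a common site. Given $S_1$, there are at most $(k-1)\Delta_*=o(p^{-(k-1)})$ choices for $S_2$. This proves the first claim. It also shows that, in the second claim, the links $S_2$ disjoint from $S_1$ have total weight $o(1)$. The links $S_2\ne S_1$ that intersect $S_1$ have total weight $o(1)$ by (a), applied with $B=S_1$. Each remaining link contributes a factor $O(1)$ by (a).

(c) By symmetry we may assume that $b$ lies in the first link of each tuple. There are at most $(k-1)\Delta_1$ choices for the pair $(a',S_1)$, and each has weight $\bp^{k-2}$. Each further link contributes a factor $O(1)$. This proves the first bound.

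For the second bound, fix $\mathfrak c$ and write $B=B(\mathfrak c)$. It suffices to prove that
\[
p\sum_{\mathfrak c':\,B(\mathfrak c')\cap B\ne\emptyset}\bp^{|B(\mathfrak c')\setminus B|}=o(1).
\]
Write $\mathfrak c'=(a';S'_1,\dots,S'_\ell)$ and $e':=S'_1\cup\{a'\}$. There are three cases. In each, the links not mentioned contribute factors $O(1)$ by (a).

Suppose first that $e'$ meets $B$, and let $j:=|e'\cap(B\cup\{b\})|\ge2$. There are $O(\Delta_j)$ choices for $(a',S'_1)$, and $S'_1$ has at least $(k-j-1)_+$ atoms outside $B\cup\{b\}$. The contribution is $O(\Delta_jp^{k-j})$ if $j<k$, and $O(p)$ if $j=k$.

Suppose next that $e'$ misses $B$, and that some $S'_j$ with $j\ge2$ meets $B$ without being contained in it. The sum over $(a',S'_1)$, including the prefactor $p$, is $O(1)$. The sum over $S'_j$ is $o(1)$ by (a).

Suppose finally that $e'$ misses $B$ and that $S'_j\subset B$ for some $j\ge2$. If $k\ge3$, there are $O(\Delta_{k-1})$ choices for $a'$, and then at most $\Delta_2$ choices for $e'\supset\{a',b\}$. The contribution is $O(\Delta_{k-1}p\cdot\Delta_2p^{k-2})=o(1)$. If $k=2$, then $a'$ is a common neighbor of $b$ and of an element of $B$, and the contribution is $O(\Gamma p)=o(1)$.
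\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pin}]
Put $\bp=K_1p$. Let $R$ be a large integer and $\xi:=\vep/R$. For $b\in V_i$, let $m_b^{(u)}$ be the conditional probability that $b$ is occupied, given the set $T_u\setminus\{i\}$ and its spins. This is a martingale in $u$ with values in $[0,\bp]$. By orthogonality of its increments, there is $s\in\{0,\xi,\dots,(R-1)\xi\}$ such that
\begin{equation}\label{eq:pigeon}
\sum_b\E\big(m_b^{(s+\xi)}-m_b^{(s)}\big)^2\le N\bp^2/R .
\end{equation}
We use this $s$. On the event $\{i\notin T_s\}$ we have $m_b=m_b^{(s)}$.

Fix $\ell\le L$. By Lemma \ref{lem:count}(b), $P_{a,\ell}(m)=\lambda_a^\ell+o(1)$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\Big|\E\sum_ag_a\big(P_{a,\ell}(\tilde\sigma)-P_{a,\ell}(m)\big)\Big|\le CN/\sqrt R+o(N)
\end{equation}
for all $\cF$-measurable $g_a\in[-1,1]$, with $C$ independent of $R$.

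Order the atoms within each link, so that each monomial of $P_{a,\ell}$ has $(k-1)\ell$ positions. Replace $\tilde\sigma$ by $m$ one position at a time. Each replacement changes the sum in \eqref{eq:goal} by an expression of the form
\[
\sum_b(\tilde\sigma_b-m_b)F_b,\qquad F_b:=\sum_{\mathfrak c}w_{\mathfrak c}\,\tilde\sigma_{B_1(\mathfrak c)} .
\]
Here $\mathfrak c$ runs over the elements of $\cC_b$ that have $b$ in the current position. The set $B(\mathfrak c)$ splits into the atoms $B_0(\mathfrak c)$ already replaced and the atoms $B_1(\mathfrak c)$ not yet replaced. The weight $w_{\mathfrak c}$ is $\cF$-measurable and satisfies $|w_{\mathfrak c}|\le\bp^{|B_0(\mathfrak c)|}$. Since the links are separated, $B_1(\mathfrak c)$ avoids the site of $b$.

We estimate $F_b$ from the new sample $T_{s+\xi}\setminus T_s$. Given $\cF$ and $\sigma$, each site outside $T_s$ lies in this sample independently with probability $\alpha:=\xi/(1-s)$. Put
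\[
\widehat F_b:=\sum_{\mathfrak c}w_{\mathfrak c}\,\tilde\sigma_{B_1(\mathfrak c)}\,\alpha^{-|B_1(\mathfrak c)|}\,1\{\text{all sites of }B_1(\mathfrak c)\text{ lie in }T_{s+\xi}\}.
\]
Given $\cF$ and $\sigma$, the mean of $\widehat F_b$ is $F_b$. Two nonzero terms are correlated only if their sets $B_1$ meet a common site. They must then share an atom, because a site has at most one occupied atom.

By spreadness, given $\cF$ and $\sigma_b$, the expectation of $|w_{\mathfrak c}w_{\mathfrak c'}|\,\tilde\sigma_{B_1(\mathfrak c)\cup B_1(\mathfrak c')}$ is at most $\bp^{|B(\mathfrak c)\cup B(\mathfrak c')|}$. Lemma \ref{lem:count}(c) now gives
\begin{equation}\label{eq:var}
\E\big[(\widehat F_b-F_b)^2\mid\cF,\sigma_b\big]\le\xi^{-2k\ell}\,o(p^{-2}),\qquad\E F_b^2\le C^2p^{-2},
\end{equation}
with $C$ independent of $R$. Since $\E(\tilde\sigma_b+m_b)\le2\bp$, the first bound shows that
\[
\E\big|(\tilde\sigma_b-m_b)(F_b-\widehat F_b)\big|=o(1).
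\]

Let $i$ be the site of $b$. On $\{i\notin T_s\}$, the variable $\widehat F_b$ is a function of the times and of the spins on $T_{s+\xi}\setminus\{i\}$. Hence
\[
\E\big[(\tilde\sigma_b-m_b)\widehat F_b\big]=\E\big[1_{i\notin T_s}\big(m_b^{(s+\xi)}-m_b^{(s)}\big)\widehat F_b\big].
\]
By the Cauchy--Schwarz inequality, \eqref{eq:pigeon} and \eqref{eq:var}, the sum of these terms over $b$ is at most $(CK_1+o(1))N/\sqrt R$ in absolute value. Adding the $(k-1)\ell$ replacements proves \eqref{eq:goal}. Now choose $R$ large enough.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tree}]
We first solve the process on a random tree, and then couple that tree to the true model.

\emph{The tree.} A \emph{node} with \emph{entry atom} $a\in V_i$ consists of $a$ together with a Poisson$(\bp)$ number of copies of each $b\in V_i$. These copies are called \emph{mates}. For each atom of the node and each edge $e$ containing it, attach a Poisson$(\bp^{k-1})$ number of copies of $e$. Each of the other $k-1$ atoms of such a copy is the entry atom of a child node. All these choices are independent. Every atom of the tree is a candidate and has its own time and mark.

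We evaluate the root by the greedy rule, recursively. Whether an atom passes depends on the earlier atoms in the edges attached to it. Whether an entry atom is occupied depends also on whether an earlier mate has passed. So the recursion follows chains of atoms with decreasing times. By \eqref{eq:A1}, each atom has on average at most $C_1=O(1)$ possible successors. The expected number of such chains with $r$ steps is thus at most $C_1^r/r!$. In particular the recursion terminates almost surely.

Let $u_a(t)$ be the probability that an entry atom $a\in V_i$ with time $t$ is occupied. Its number of occupied links is Poisson with mean
\[
\zeta_a(t):=\sum_{S\text{ link of }a}\ \prod_{b\in S}\bp\int_0^tu_b(t')\,dt' .
\]
So it passes with probability $g_a(t)/\bp$, where
\[
g_a(t):=\frac{m_a}{1-ty_i}\exp\big\{(1-\theta)(\lambda_at^{k-1}-\zeta_a(t))\big\}.
\]
Independently, the times of the mates that pass form a Poisson process with intensity $\sum_{b\in V_i}g_b$. Therefore
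\[
\bp\,u_a(t)=g_a(t)\exp\Big\{-\int_0^t\sum_{b\in V_i}g_b(t')\,dt'\Big\}.
\]
By Gronwall's inequality, this finite system has at most one bounded solution. The constant functions $u_a=m_a/\bp$ solve it: they give $\zeta_a(t)=\lambda_at^{k-1}$, and they make the last exponential equal to $1-ty_i$. It follows that $\omega_a$ has exactly the law $Q_a$ at the root of the tree.

\emph{Good trees.} Fix $r$. Expand the nodes of depth less than $r$, and keep only the entry atoms at depth $r$. Call the result \emph{good} if its atoms are distinct, its nodes lie at distinct sites, and its atom set contains no edge of $\cE$ other than the edges of the tree.

The expected size of the truncated tree is bounded. So, to show that it is good with probability $1-o(1)$, we may stop when it exceeds a fixed size $w$. Generate the mates and edges one at a time, as arrivals of Poisson processes. Let $B$ be the current atom set, with $|B|\le w$, and suppose that the current tree is good. We check that arrivals which destroy goodness have total rate $o(1)$.

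A new mate repeats an atom of $B$ at rate $O(p)$. It completes an edge with atoms of $B$ at rate $O(\Delta_{k-1}p)$ if $k\ge3$, and at rate $O(\Delta_*p)$ if $k=2$.

A new edge $e$, attached at $b\in B$, meets another site of the tree at rate $O(\Delta_*p^{k-1})$. Suppose that it does not, but that it creates a further edge $e'\subset B\cup e$. Let $j:=|e'\setminus B|\in\{1,\dots,k-1\}$. If $j\le k-2$, there are $O(\Delta_{k-j})$ choices for $e'$, and then at most $\Delta_{j+1}$ choices for $e$. The rate is
\[
O\big(\Delta_{k-j}p^j\cdot\Delta_{j+1}p^{k-1-j}\big)=o(1).
\]
If $j=k-1$, then $e\setminus\{b\}$ is a link both of $b$ and of another atom of $B$. The rate is $O(\Gamma p^{k-1})=o(1)$.

\emph{The coupling.} Let $\mathfrak t$ be a good truncated tree with at most $w$ atoms, of which $j$ are not the root. Let $\mathcal I$ and $\mathcal B$ be the sets of sites and atoms of its expanded nodes. The probability that the random tree equals $\mathfrak t$ is
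\begin{equation}\label{eq:treeprob}
\bp^{\,j}\exp\Big\{-\bp\sum_{i\in\mathcal I}|V_i|-\bp^{k-1}\sum_{b\in\mathcal B}\deg(b)\Big\},
\end{equation}
where $\deg(b)$ is the number of edges containing $b$.

In the true model, condition on the root being a candidate. Let $\mathcal A_{\mathfrak t}$ be the event that
\begin{itemize}
\item all atoms of $\mathfrak t$ are candidates;
\item no other atom at a site of $\mathcal I$ is a candidate;
\item no edge outside $\mathfrak t$ that meets $\mathcal B$ consists of candidates.
\end{itemize}
These events are disjoint for distinct $\mathfrak t$, since $\mathfrak t$ can be recovered by exploring from the root.

Given the first requirement, the others are decreasing events of independent indicators. By Harris' inequality \cite{Har}, their joint probability is at least the product of the probabilities for the individual atoms and edges. The atoms, and the edges meeting $\mathfrak t$ in one atom, contribute at least $1-o(1)$ times the exponential in \eqref{eq:treeprob}. The edges meeting $\mathfrak t$ in between $2$ and $k-1$ atoms contribute $1-o(1)$, by \eqref{eq:A2}. By goodness, no further edge lies inside $\mathfrak t$. So $\P(\mathcal A_{\mathfrak t})$ is at least $1-o(1)$ times \eqref{eq:treeprob}.

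We can therefore couple the two models so that, with probability $1-o(1)$, the event $\mathcal A_{\mathfrak t}$ occurs for the sampled tree $\mathfrak t$, with the same times and marks. On this event the two recursions for $\omega_a$ coincide, unless a decreasing chain reaches depth $r$. Indeed, the only additional edge that the true recursion could use is the parent edge of an entry atom. When that atom is evaluated, its parent has a later time, so this edge is not counted. The exceptional event has probability at most $C_1^r/r!$. Let $n\to\infty$ and then $r\to\infty$.

For two roots, use two independent trees. The hypothesis on $a,b$ says that the initial forest is good, and the same argument applies.
\end{proof}

\section{Proof of applications}\label{sec:pa}

\subsection{Proof of Theorem \ref{thm:potts}}
We use the following theorem of Bernshteyn, Brazelton, Cao and Kang \cite{BBCK}. Fix $\vep_0>0$, let $\Delta$ be sufficiently large, and let $q'\ge(1+\vep_0)\Delta/\log\Delta$. Then every triangle-free graph with $n'$ vertices, $e'$ edges and maximum degree at most $\Delta$ has at least
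\begin{equation}\label{eq:bbck}
(1-1/q')^{e'}\big((1-\delta)q'\big)^{n'},\qquad\delta:=4e^{\Delta/q'}/q',
\end{equation}
proper $q'$-colorings.

\begin{proof}[Proof of (a)]
Let the degrees be at most $Cq$, and drop $\G_n$ and $\beta$ from the notation. For $\gamma>0$ and $q/2\le q'\le q$, let $Z^\gamma(q')$ be the partition function with $q'$ colors and an additional non-interacting vacant state of weight $\gamma q$. Apply \eqref{eq:main2} as in Example (a), with $p=1/(q'+\gamma q)$. This gives
\[
\log Z^\gamma(q')=\mathsf M^\gamma(q')+o(n).
\]
Here $\mathsf M^\gamma(q')$ is defined like $\mathsf M(q')$, except that $x_u$ is a probability vector on $[q']\cup\{\varnothing\}$ and the term $\sum_ux_u(\varnothing)\log(\gamma q)$ is added. In particular $\mathsf M^\gamma(q')\ge\mathsf M(q')$.

We need one elementary operation. Suppose that each $x_u$ is a probability vector on $q'$ colors and $j$ extra states, with mass $\kappa_u$ on the extra states. Let $x'_u$ be obtained by spreading this mass uniformly over the $q'$ colors. Write $\mathsf b$ for the binary entropy function. Concavity of entropy and a direct expansion give
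\begin{align}
\Ent(x_u)&\le\Ent(x'_u)+\mathsf b(\kappa_u)+\kappa_u\log(j/q'),\label{eq:fill1}\\
\sum_{uv\in E}\sum_{r\le q'}x'_u(r)x'_v(r)&\le\sum_{uv\in E}\sum_{r\le q'}x_u(r)x_v(r)+\frac{Cq}{q'}\sum_u\kappa_u .\label{eq:fill2}
\end{align}

For the upper bound, note that $Z(q)\le Z^\gamma(q)$. Taking $j=1$ and $q'=q$ above gives
\[
\mathsf M^\gamma(q)-\mathsf M(q)\le n\max_{\kappa\in[0,1]}\{\mathsf b(\kappa)+\kappa\log\gamma+C\kappa\}=n\log(1+\gamma e^C).
\]
Let $\gamma\to0$ after $n\to\infty$.

For the lower bound, fix $\vep\in(0,1/4)$ and put $q_2=\lceil\vep q\rceil$ and $q_1=q-q_2$. There is $\gamma>0$, independent of $n$, such that for large $n$ every induced subgraph satisfies
\[
Z_{\G_n[U]}(q_2,\beta)\ge(\gamma q)^{|U|}.
\]
For $\beta<\infty$ this follows from Jensen's inequality, which gives the lower bound $q_2^{|U|}e^{-\beta e(U)/q_2}$. For $\beta=\infty$ it follows from \eqref{eq:bbck}. Summing over the set $U$ of vertices that use the last $q_2$ colors, we get $Z(q)\ge Z^\gamma(q_1)$. Hence $\log Z(q)\ge\mathsf M(q_1)-o(n)$.

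Now take a maximizer for $\mathsf M(q)$, and regard its $q_2$ least used colors as extra states. The average of the $\kappa_u$ is at most $2\vep$. By \eqref{eq:fill1} and \eqref{eq:fill2},
\[
\mathsf M(q_1)\ge\mathsf M(q)-n\big(\mathsf b(2\vep)+4C\vep\big).
\]
Let $\vep\to0$.
\end{proof}

\begin{proof}[Proof of (b)]
Put $c_n=(1-e^{-\beta})d_n/q$. By regularity, $1/n$ times the objective in $\mathsf M$ is the average over the edges $uv$ of
\begin{equation}\label{eq:edge}
\tfrac12\big(\Ent(x_u)+\Ent(x_v)\big)-\tfrac12c_nq\sum_rx_u(r)x_v(r).
\end{equation}
Write $x_u(r)=s_r(1+z_r)/q$ and $x_v(r)=s_r(1-z_r)/q$, where $|z_r|\le1$ and the $s_r\ge0$ have average one. Then \eqref{eq:edge} equals
\[
\log q+\frac1q\sum_r\Big[-s_r\log s_r-s_rI(z_r)-\tfrac12c_ns_r^2(1-z_r^2)\Big]\le\log q+\frac1q\sum_r\phi(s_r),
\]
where $\phi(s):=-s\log s-c_ns^2/2+s\Psi(c_ns)$.

We claim that $\phi$ is concave. It is continuously differentiable on $(0,\infty)$, and $\phi''<0$ when $g:=c_ns<1$. For $g>1$, let $z>0$ solve $z=\tanh(gz)$. Then
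\[
\Psi'(g)=\frac{z^2}2,\qquad\frac{dz}{dg}=\frac{z(1-z^2)}{1-g(1-z^2)},\qquad s\phi''(s)=\frac{g^2(1-z^2)-1}{1-g(1-z^2)} .
\]
We have $g^2(1-z^2)=(gz/\sinh(gz))^2<1$. So the numerator in the last fraction is negative and the denominator is positive, which proves the claim. By Jensen's inequality, \eqref{eq:edge} is at most $\log q+\phi(1)=\log q-c_n/2+\Psi(c_n)$.

For the reverse bound, let $z$ be a maximizer in $\Psi(c_n)$. On one side of the bipartition, give mass $(1+z)/q$ to $\lfloor q/2\rfloor$ colors and mass $(1-z)/q$ to another $\lfloor q/2\rfloor$ colors. On the other side, exchange these two masses. If $q$ is odd, the remaining color gets mass $1/q$. This choice attains the upper bound up to $O(1/q)$. Now apply part (a).
\end{proof}

\subsection{Proofs of Theorems \ref{thm:gnp} and \ref{thm:gnm}}
We work in Example (b), so $N=\binom n2$ and $\E_\pi X=(\mu+o(1))Np$. Given $m$ with $m_a=O(p)$, let $W_m$ be the step function equal to $m_{ij}/p$ on the $(i,j)$ square of side $1/n$, and equal to $1$ on the diagonal squares. Uniformly over such $m$,
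\begin{equation}\label{eq:dict}
\frac{D(m)}{Np}=\int h(W_m)+o(1),\quad\frac{\Lambda(m)}{Np}=\mu\,t(H,W_m)+o(1),\quad\frac{|m|}{Np}=\int W_m+o(1).
\end{equation}
Conversely, let $W\in\mathcal W$, and define $m_{ij}/p$ as the average of $W$ over the $(i,j)$ square. Then $W_m\to W$ boundedly and in $L^1$, so the three quantities in \eqref{eq:dict} converge to their values at $W$.

\begin{proof}[Proof of Theorem \ref{thm:gnp}]
Replacing $m_a$ by $\min(m_a,p)$ increases neither $D$ nor $\Lambda$. So the minimum in \eqref{eq:main1} may be taken over $m\le p$. Now \eqref{eq:gnp} follows from \eqref{eq:dict}, its converse, and the homogeneity and continuity of $J$.

If $H$ is Sidorenko, replacing $W$ by the constant $\min(\int W,1)$ increases neither term of \eqref{eq:gnp}. For the first term this is Jensen's inequality, together with $h(1)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gnm}]
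Take $p=M/N$ and $x=\eta\E X_H=(\eta\mu+o(1))M$. Let $\P_M$ be the law of $G(n,M)$. Then $\P_M(X\le x)$ is nonincreasing in $M$, and $\pi(|\sigma|=M)\ge1/(N+1)=e^{-o(M)}$. Therefore
\begin{equation}\label{eq:equiv}
\log\P_M(X\le x)=\log\pi(X\le x,\ |\sigma|\ge M)+o(M).
\end{equation}

For the lower bound, fix $W\in\mathcal W$ with $\int W=1$. Apply Proposition \ref{prop:low} to the vector $m$ obtained from $(1+2\delta)W$, and let $\delta\to0$.

For the upper bound, fix $A>0$ and put
\[
\Xi:=\E_\pi\big[1_{X\le x}\,e^{-A(M-|\sigma|)_+}\big].
\]
This dominates the probability on the right of \eqref{eq:equiv}. The corresponding tilted law $\nu$ is $2e^Ap$-spread for large $n$, and
\[
-\log\Xi=\KL(\nu\|\pi)+A\,\E_\nu(M-|\sigma|)_+ .
\]
By Proposition \ref{prop:up} and \eqref{eq:dict}, the limit inferior of the left side of \eqref{eq:gnm} is at least
\begin{equation}\label{eq:pen}
\inf_{W\in\mathcal W}\Big\{\int h(W)+\mu J(\eta,t(H,W))+A\Big(1-\int W\Big)_+\Big\}.
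\end{equation}

By comparison with $W=1$, we need only consider $W$ whose objective is at most $\mu$. For these, $\int h(W)$ and $t(H,W)$ are bounded independently of $A$, and $w:=\int W\ge1-\mu/A$. We have the identities
\[
\int h(W)=w\int h(W/w)+h(w),\qquad t(H,W)=w^k\,t(H,W/w).
\]
So replacing $W$ by $W/w$ does not increase the objective if $w\ge1$. If $w<1$, it increases the objective by an amount that tends to zero uniformly as $A\to\infty$. Letting $A\to\infty$ in \eqref{eq:pen} proves \eqref{eq:gnm}.

If $H$ is Sidorenko, then $t(H,W)\ge1$ whenever $\int W=1$, so $W=1$ is optimal. Otherwise there is $W\in\mathcal W$ with $\int W=1$ and $t(H,W)<1$. Since $\eta<1$, we have $J(\eta,t(H,W))<J(\eta,1)$. For large $\mu$, this $W$ gives a value strictly below $\mu J(\eta,1)$.
\end{proof}

\end{document}
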